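\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\nopagebreak\hfill$\Box$\par\medskip}
\def\step#1#2{\medskip\noindent{\bf Step #1 --- #2}\ }
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\P{{\mathbb P}}
\def\O{{\cal O}}\def\F{{\cal F}}\def\K{{\cal K}}\def\L{{\cal L}}\def\N{{\cal N}}
\def\Ob{{\cal O}b}\def\CM{\overline{\cal M}}
\def\vir{{\rm vir}}\def\Re{{\rm Re}\,}
\def\del{\overline\partial}\def\bd{\partial}
\def\a{\alpha}\def\la{\lambda}\def\ep{\varepsilon}
\def\bt{{\bf t}}\def\bs{{\bf s}}
\def\zsum{\sideset{}{^{\zeta}}\sum}

\title{\bf The Gromov-Witten invariants of spin curves\\ and of K\"ahler surfaces with $p_g>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

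\begin{document}
\maketitle

\begin{abstract}
Lee and Parker expressed the local Gromov-Witten invariants of a spin curve through the Euler class of a real obstruction bundle. This paper evaluates those invariants in closed form, in all genera and degrees and for all descendant insertions. It also shows that they determine the invariants of every K\"ahler surface with $p_g>0$, with no assumption on the canonical divisor. The spin GW/Hurwitz correspondence, the universality conjecture for surfaces of general type with $p_g>0$, and the Virasoro conjecture for all surfaces with $p_g>0$ follow.
\end{abstract}

\bigskip

A holomorphic 2-form on a compact K\"ahler surface $X$ confines the Gromov-Witten theory of $X$ to a neighborhood of a canonical divisor. Lee and Parker \cite{LP1} used this to write the GW invariants of $X$ as sums of local invariants, one for each connected component of the divisor. A smooth reduced component $D$ has a normal bundle $N$ with $N^2=K_D$, so $(D,N)$ is a spin curve. The main theorem of \cite{LP2} (see also Zinger \cite{Z}) states that, when $D$ has positive genus,
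\begin{equation}\label{LP}
GW^{loc}_{g,n}(N,d)\ =\ \hat{ev}_*\big([\CM_{g,n}(D,d)]^{\vir}\cap e(\Ob)\big),
\end{equation}
where $\Ob$ is an oriented real vector bundle and $\hat{ev}$ is the natural map to $\CM_{g,n}\times D^n$.

This leaves two problems. The first is to evaluate the right-hand side. The invariants without insertions are spin Hurwitz numbers, which were computed by Gunningham \cite{Gu}. The descendants of the point class in degrees one and two were conjectured by Maulik and Pandharipande \cite{MP} and established by Kiem and Li \cite{KL} and by Lee \cite{L2}. For all degrees, Lee \cite{L3} conjectured a spin GW/Hurwitz correspondence. Giacchetto, Kramer, Lewa\'nski and Sauvaget \cite{GKLS} proved it for $D=\P^1$ and reduced the general case to a conjectural degeneration formula. The correspondence does not address descendants of the identity or of the odd classes.

The second problem is that $X$ may have no smooth canonical divisor. A minimal surface of general type with $p_g>0$ is nevertheless conjectured to have the invariants of a spin curve (\cite{MP}, \cite[Conjecture 1.2]{KL}). Kiem and Li announced this for a class of surfaces that includes those with a reduced canonical divisor, by deforming the germ of the divisor \cite{KL}.

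We solve both problems. The solution rests on two facts.

\medskip
\noindent{\bf Odd Contact Property:} {\em When a spin curve degenerates to a curve with a separating node, the maps with an even contact order at the node contribute zero.}

\medskip
\noindent{\bf Smoothing Property:} {\em The germ of a surface along a numerically connected canonical divisor, reduced or not, can be carried by finitely many small deformations to a germ with a smooth canonical divisor.}
\medskip

To state the result, let $\bt=(\bt_0,\bt_1,\dots)$ be a sequence of general cohomology classes, with anticommuting coefficients on the odd cohomology, and let $t_k$ be the component of $\bt_k$ in $H^0$. Set
\begin{equation}\label{defZ}
Z_X(\bt)\ =\ \exp\sum_{A\neq0}\sum_{g,n}\frac{q^A}{n!}\Big\langle\Big(\sum_k\tau_k(\bt_k)\Big)^n\Big\rangle_{g,A}.
\end{equation}
No genus variable is needed, because the dimension constraint determines $g$. Define $Z_{D,N}$ in the same way from the local invariants of a spin curve. A power series $w(t_0,t_1,\dots)$ has a cohomology-valued evaluation $w(\bt)$, defined by the cup product.

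The answer involves some universal series in the $t_k$. Let $u$ be the solution of $u=\sum t_ku^k/k!$, let $I_j=\sum_k t_{j+k}u^k/k!$ be the variables of Itzykson and Zuber \cite{IZ}, and put
\[
\gamma_k=\frac{k!}{(2k+1)!}(-2)^{-k},\qquad \eta_k=\frac23+\frac25+\dots+\frac2{2k+1},\qquad \eta_0=0.
\]
Define $x(y)$ by the equation
\begin{equation}\label{defx}
y\ =\ x-\sum_{k\ge0}\gamma_kI_{k+1}\,x^{2k+1},
\end{equation}
and write $x_n=x(n)$. The coefficient of each monomial in the $t_k$ is an odd polynomial in $y$. Hence the coefficients of
\[
\varphi(m,n)=\log\Big(\frac{x_m+x_n}{m+n}\cdot\frac{m-n}{x_m-x_n}\Big)
\]
are polynomials in $m$ and $n$. Let $\sum^\zeta_m$ be the operation that replaces $m^j$ by $\zeta(-j)$ in each coefficient. For $n\ge1$ set
\begin{align}
w_n&=nu+\frac18\int_0^n\big(y^2-x(y)^2\big)\,dy,\label{defw}\\
\kappa_n&=\frac{2^{n-1}}{(n!)^2}\Big(\frac n{x_n}\Big)^{2n}\exp\Big(\zsum_m\varphi(m,n)-\varphi(n,n)-\sum_{k\ge1}\eta_k\gamma_kI_{k+1}x_n^{2k+1}\Big).\label{defkappa}
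\end{align}
A strict partition $\la$ is a finite set of positive integers, with sum $|\la|$ and cardinality $\ell(\la)$. Set
\begin{equation}\label{defa}
W_\la=\sum_{n\in\la}w_n,\qquad a_\la=\prod_{n\in\la}\kappa_n\prod_{m<n\in\la}\Big(\frac{x_n-x_m}{x_n+x_m}\Big)^2.
\end{equation}

Finally, let $X$ be a K\"ahler surface with $p_g>0$, with exceptional classes $e_i$ over its minimal model, and let $\chi=\chi(\O_X)$. Define integers $\sigma(B)$, for $B\in H_2(X;\Z)$, by $\sum\sigma(B)q^B=S\cdot\prod_i(1+q^{e_i})$, where
\begin{itemize}
\item $S=1$ if the minimal model is a K3 surface or a torus;
\item $S=1+(-1)^\chi q^K$ if it is of general type with canonical class $K$;
\item $S=(1-q^F)^{\chi+2b-2}\prod_j(1+q^{F_j}+\dots+q^{(m_j-1)F_j})$ if it is properly elliptic over a curve of genus $b$, with fiber $F$ and multiple fibers $m_jF_j$.
\end{itemize}
These integers are the Seiberg-Witten invariants of $X$, although we will not use that.

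\bigskip
\noindent{\bf Main Theorem.} {\em
{\rm(a)} For every spin curve $(D,N)$ of genus $h\ge0$,
\begin{equation}\label{mainA}
Z_{D,N}(\bt)\ =\ \sum_{\la\ {\rm strict}}(-1)^{h^0(N)\ell(\la)}\,q^{|\la|}\,a_\la^{1-h}\,\exp\int_DW_\la(\bt).
\end{equation}
{\rm(b)} For every compact K\"ahler surface $X$ with $p_g>0$,
\begin{equation}\label{mainB}
Z_X(\bt)\ =\ \sum_{B_1,B_2,\dots}\ \prod_{n\ge1}\Big(\sigma(B_n)\,q^{nB_n}\,\kappa_n^{-B_n^2}\exp\int_{B_n}w_n(\bt)\Big)\prod_{m<n}\Big(\frac{x_n+x_m}{x_n-x_m}\Big)^{2B_m\cdot B_n},
\end{equation}
where the sum is over the sequences in $H_2(X;\Z)$ with finitely many nonzero terms.}
\bigskip

Three conjectures follow.
\begin{enumerate}
\item Let $\omega$ be the point class of $D$ and put $p_j(\la)=\sum_{n\in\la}n^j$. For disconnected domains without contracted connected components, (\ref{mainA}) gives
\begin{equation}\label{GWH}
\Big\langle\prod_i\tau_{k_i}(\omega)\Big\rangle^\bullet_d=\sum_{|\la|=d}(-1)^{h^0(N)\ell(\la)}a_\la(0)^{1-h}\prod_i\gamma_{k_i}\,p_{2k_i+1}(\la).
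\end{equation}
By the formula of \cite{Gu}, the right-hand side is the spin Hurwitz number with completed cycles. Thus (\ref{GWH}) is the correspondence conjectured in \cite{L3}.
\item If $X$ is minimal of general type, then (\ref{mainB}) is (\ref{mainA}) with $[D]=K$, $h=K^2+1$ and parity $\chi$. This is the conjecture of \cite{MP} and \cite{KL}.
\item The Virasoro conjecture holds for every K\"ahler surface with $p_g>0$ (Theorem~\ref{Vir}). It was known for toric Fano surfaces \cite{Gi}, which we use. It was recently announced for complete intersections \cite{O} and proved for Enriques surfaces \cite{GWY}.
\end{enumerate}

Section~1 reviews local invariants. Sections~2 and 3 extend $\Ob$ over the twisted degenerations of Abramovich and Fantechi \cite{AF} and prove the Odd Contact Property; for spin Hurwitz numbers the analogous cancellation is in \cite{LP3} and \cite{Gu}. Section~4 treats multiple fibers, whose invariants without insertions were found by Lee \cite{L1}. Section~5 reduces all spin curves to $\P^1$, adapting the monodromy and elliptic vanishing arguments of Okounkov and Pandharipande \cite{OP}. Section~6 solves the case of $\P^1$, starting from the theorem of \cite{GKLS}. Section~7 proves the Smoothing Property by a dimension count that is valid even when the deformations are obstructed. The Main Theorem is proved in Section~8 and the Virasoro constraints in Section~9.

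\section{Local invariants of canonical germs}

A {\em canonical germ} is a complex surface $(U,J)$, tamed by some symplectic form, together with a holomorphic 2-form $\a$ whose zero divisor $D$ is compact. We shrink $U$ when convenient, and arrange that it retracts onto $D$. Following \cite{LP1}, choose a hermitian metric, define $K_\a$ by $\langle v,K_\a v'\rangle=\Re\a(v,v')$, and set $J_\a=(1+JK_\a)^{-1}J(1+JK_\a)$. This equals $J$ along $D$, so it is tame near $D$. A pointwise computation shows that $\Re\a(v,J_\a v)>0$ for every $v\ne0$ based at a point outside $D$. Hence:
\begin{equation}\label{loc}
\text{a nonconstant $J_\a$-holomorphic stable map with $\textstyle\Re\int f^*\a\le0$ has image in $D$.}
\end{equation}
The form $\a$ vanishes on $H_2(U)$, so the moduli spaces in nonzero classes are compact. Their virtual classes \cite{LT1} define the local invariants, and we form $Z_{U,\a}$ as in (\ref{defZ}).

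We use the standard invariance property: in a connected family of tame structures, the invariants of an open subset of the parameterized moduli space that is proper over the parameters are constant. Thus $Z_{U,\a}$ does not depend on the metric or the taming form, and is unchanged when $\a$ is scaled. For a compact K\"ahler surface, $Z_X$ is the product of the series $Z_{U,\a}$ of the connected components of a canonical divisor \cite{LP1}. For projective targets the symplectic and algebraic virtual classes agree \cite{LT2}.

\begin{lemma}\label{conserve}
Let $(J_\ep,\a_\ep)$ be a smooth family of complex structures and holomorphic 2-forms on $U$, equal to $(J,\a)$ at $\ep=0$. Let $U_\ep\subset U$ be the germ along the zero divisor $D_\ep$ of $\a_\ep$ near $D$. For small $\ep$, each given local invariant of $(U,\a)$ in a class $A$ is the sum of the corresponding invariants of $(U_\ep,\a_\ep)$ over the classes that map to $A$.
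\end{lemma}

\pf Fix $g,n,A$ and a neighborhood $U'\Subset U$ of $D$. Consider the stable maps into $\overline{U'}$ that are holomorphic for the structure defined by $J_\ep$ and $e^{i\theta}\a_\ep$. By Gromov compactness and (\ref{loc}), they all lie in $U'$ once $\ep$ is small, uniformly in $\theta$. Their invariants are therefore independent of $(\ep,\theta)$. Choose $\theta$ with $\Re\, e^{i\theta}\int_A\a_\ep\le0$. By (\ref{loc}) the maps are then exactly the maps into $D_\ep$. \qed

In particular, the local invariants of spin curves are deformation invariant. Next suppose that $D=(m-1)C$ with $C$ smooth. The deformation to the normal cone, with the forms $\ep^{-m}\a$, shows that the germ has the invariants of the normal bundle $N$ of $C$, equipped with the tautological form given by $N^m\cong K_C$. For $m=2$ this is a spin curve.

\section{The obstruction bundle over twisted curves}

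A twisted curve is a compact nodal orbifold curve with balanced nodes. Consider a line bundle $L$ on a family of twisted curves over a base $M$, and a continuous family of operators $\L=\del+R$ on the fibers, where $R$ is a complex antilinear bundle map. Assume that $R$ vanishes near the orbifold points. Near any other node, where the family is $zw=\ep$, assume that $R\xi=(r_1d\bar z+r_2d\bar w)\bar\xi$ with $r_1,r_2$ bounded. Sections are required to be continuous in orbifold charts.

\begin{lemma}\label{bundle}
If all the operators $\L$ are injective, their cokernels form a canonically oriented vector bundle over $M$.
\end{lemma}

\pf The dual of the cokernel is the space of sections $\zeta$ of $\omega_C\otimes L^{-1}$ that solve the adjoint equation. On a neck write $\zeta=g\,dz/z$. The equation becomes $\del g=(r'_1d\bar z+r'_2d\bar w)\bar g$ with $r'_i$ bounded. By the similarity principle, $g=e^{\sigma_1(z)+\sigma_2(w)}g_0$, where $g_0$ is holomorphic and the $\sigma_i$, being Cauchy transforms of bounded functions, are uniformly H\"older. So $g$ is bounded on the neck by a multiple of its size on the two ends, and bounded families of solutions are equicontinuous in $(z,w)$.

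With elliptic estimates away from the nodes, this shows that a sequence of solutions of supremum norm one on converging fibers subconverges to a nonzero solution on the limit. The dimension of the solution space is fixed by the index, so these spaces form a vector bundle.

The same argument applies to $\del+\tau R$, $0\le\tau\le1$, after one stabilizes, locally on $M$, by a finite-dimensional complex space of forms supported away from the nodes. Hence the determinant lines form a line bundle over $M\times[0,1]$. We give it the complex orientation at $\tau=0$. \qed

We apply this to maps $f:C\to W$ of the following kind. The target $W$ is a twisted curve whose orbifold points are its nodes and at most one marked point. It carries a line bundle $\N$ with $\N^2\cong\omega_W^{\log}$, on which each isotropy group acts by a character of order two. The map is nonconstant on each connected component of $C$. The orbifold points of $C$ are the preimages of those of $W$, and there $f$ is an isomorphism of orbifold charts. The {\em contact order} $e$ at such a point is the index of the isotropy group of $C$ in that of $W$. Thus $L=f^*\N$ has monodromy $(-1)^e$. Over the marked point of $W$ we allow only odd contact orders.

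The differential of $f$ is a section $s$ of $\omega_C^{\log}\otimes L^{-2}$. A hermitian metric on $L$ gives a conjugation $\dagger:\Lambda^{1,0}\otimes L^{-1}\to\Lambda^{0,1}\otimes L$. Choose a function $\varrho\ge0$ on the family that vanishes near the orbifold points and is not identically zero on any uncontracted component. Set
\begin{equation}\label{defL}
\L\xi=\del\xi+\varrho\,(s\xi)^\dagger.
\end{equation}
If $\L\xi=0$ on the normalization of $C$, then Stokes' theorem gives
\begin{equation}\label{stokes}
\int_C\varrho\,|s\xi|^2\ =\ c\sum{\rm Res}\,(s\xi^2)
\end{equation}
with a constant $c>0$. The residues cancel at the nodes, and they vanish at the marked points because $\xi$ does. So $\xi$ is holomorphic and vanishes on every uncontracted component. It is constant on the other components, and therefore $\xi=0$. This is the vanishing argument of \cite{LP1,LP2}.

Lemma~\ref{bundle} now gives an oriented bundle $\Ob$ of even rank. Its isomorphism class is independent of the metric and of $\varrho$, since both lie in convex sets.

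When $W=D$ is smooth and $\varrho$ is constant, (\ref{defL}) is the operator of \cite{LP2}, up to a rescaling of $\xi$. The local frames in \cite{LP2} consist of forms supported away from the nodes, and these pair continuously with the solutions $\zeta$ above. The orientation there is defined by the same homotopy. So $\Ob$ is the bundle in (\ref{LP}). For $D=\P^1$ it is the usual obstruction bundle $R^1\pi_*f^*\O(-1)$ of an exceptional curve. In all cases, then, the local descendant invariants are integrals against $[\CM_{g,n}(D,d)]^\vir\cap e(\Ob)$.

\begin{lemma}\label{flip}
Suppose that the family has a distinguished node of even contact order, with ordered branches. Let $\Ob^-$ be the bundle obtained by multiplying the gluing of $L$ at that node by $-1$. Then $e(\Ob^-)=-e(\Ob)$.
\end{lemma}

\pf Separate the node into points $p,p'$, and let $\Ob'$ be the cokernel bundle of $\L$ on the sections that vanish at both. Extending a vector to a section and applying $\L$ defines a bundle map $\delta:L_p\oplus L_{p'}\to\Ob'$. Trivialize $L$ at the node so that the two residues of $s\xi^2$ are $\xi_p^2$ and $-\xi_{p'}^2$. This trivialization is unique up to sign, so the real planes
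\[
\Lambda^\pm_\tau=\big\{\big(\tau a+ib,\ \pm(a+i\tau b)\big)\ \big|\ a,b\in\R\big\},\qquad 0\le\tau\le1,
\]
are globally defined. Orient them by $(a,b)$. On each of them
\[
\Re(\xi_p^2-\xi_{p'}^2)=(\tau^2-1)(a^2+b^2)\le0.
\]
By (\ref{stokes}) and the argument following it, $\delta$ is injective on each of these planes. We obtain two homotopies of oriented bundles $\Ob'/\delta(\Lambda^\pm_\tau)$.

At $\tau=1$ the planes are the complex lines $\xi_{p'}=\pm\xi_p$, with their complex orientations. The quotients are then $\Ob$ and $\Ob^-$. They have their canonical orientations, because the corresponding exact sequences for $\del$ are complex linear. At $\tau=0$ the two planes coincide and have opposite orientations. \qed

\section{A degeneration formula}

Write $Z_{D,N}=\sum q^dZ_d(D;\bt)$. Then $Z_d$ is an integral over degree $d$ maps whose domains may be disconnected but have no contracted connected component. All domains in this section are of that kind.

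Let $(D_1,N_1)$ and $(D_2,N_2)$ be spin curves. Join them at a point $o$, and let ${\cal D}\to\Delta$ be a smoothing with smooth total space. Over a small disk $\Delta$, the bundle $\omega_{{\cal D}/\Delta}(D_1)$ has a square root $N$ that restricts to $N_1$ and $N_2(o)$. The smooth fibers are spin curves, denoted $D_1\#D_2$. Genus and parity add under this operation \cite{C}. Every cohomology class on $D_1\#D_2$ comes from a class on $\cal D$.

\begin{prop}\label{degen}
For each spin curve with a base point and each partition $\mu$ of $d$ into odd parts, there is a series $v_\mu(D;\bt)$ such that
\begin{equation}\label{degeneq}
Z_d(D_1\#D_2;\bt)\ =\ \sum_{\mu\ {\rm odd}}\frac{\prod\mu_j}{|{\rm Aut}\,\mu|}\ v_\mu(D_1;\bt|_{D_1})\,v_\mu(D_2;\bt|_{D_2}).
\end{equation}
\end{prop}

\pf Put $r=2\cdot d!$. We use the following results of \cite[\S\S3--5]{AF}, with the constant twisting choice $r$. Their proofs apply equally to disconnected domains.

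There is a proper stack $\K\to\Delta$ of stable maps to expansions of the fibers of $\cal D$, in which every node of the target has isotropy group $\Z_r$. Its general fiber is the usual moduli space, and the virtual classes of its fibers are homologous. There are similar stacks $\K_i$ of maps to expansions of $(D_i,o)$.

Let $\Xi$ be a splitting of the genus and the marked points, together with ordered contact orders $\mu_1,\dots,\mu_\ell$. Let $\K_\Xi$ be the stack of maps in $\K_0$ with a chosen node of the target, and a labeling of its preimages, that split the map according to $\Xi$. There is a forgetful map $\iota:\K_\Xi\to\K_0$ and a proper \'etale map $\phi:\K_\Xi\to\K_1\times\K_2$ of degree $\prod\mu_j/r$, and
\begin{equation}\label{AF}
[\K_0]^\vir=\sum_\Xi\frac r{\ell!}\ \iota_*\phi^*\big([\K_1]^\vir\times[\K_2]^\vir\big).
\end{equation}

On the universal expansion, the pullback of the divisor $D_1$ is $r$ times a Cartier divisor, whose line bundle has a faithful character at each node. Hence $\N=N\otimes\O(-\frac12D_1)$ is defined. It is a square root of the dualizing sheaf, with a character of order two at each node. Section~2 therefore extends $\Ob$ over all of $\K$, and $Z_d(D_1\#D_2)$ can be computed from (\ref{AF}). For the $\psi$ classes we use the cotangent lines of the twisted domains. On $\K_\Xi$ all insertions are then pulled back by $\phi$.

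In the same way, $\N_i=N_i\otimes\O(\frac12o)$ defines a bundle $\Ob_i$ on $\K_i$ when all the $\mu_j$ are odd. Let $v_\mu(D_i;\bt)$ be the generating series of descendant integrals against $[\K_i]^\vir\cap e(\Ob_i)$.

Suppose first that all the $\mu_j$ are odd. Sections of $L$ vanish at the $\ell$ distinguished nodes, so $\L$ is a direct sum of operators on the two halves of the domain. On the two halves of the target, $\N$ is fiberwise isomorphic, as a square root, to $\N_1$ and $\N_2$. Such isomorphisms exist globally on a finite \'etale cover of $\K_\Xi$. Hence $e(\Ob)=\phi^*(e(\Ob_1)\,e(\Ob_2))$ in rational cohomology. These terms give the right-hand side of (\ref{degeneq}).

Now suppose that some $\mu_j$ is even. A map on a domain glued at the $j$th node consists of a map on the partial normalization and a 2-isomorphism between its restrictions to the two preimages of the node. Composing this 2-isomorphism with a generator of $\Z_r$ defines an automorphism of $\K_\Xi$ that commutes with $\phi$. It preserves the virtual class, the insertions, and the map on the partial normalization. It multiplies the gluing of $L$ by $-1$. By Lemma~\ref{flip} the contribution of $\Xi$ equals its own negative, so it is zero. \qed

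\section{Multiple fibers}

Let $E$ be an elliptic curve and $N$ a line bundle of exact order $m$, and let $F\to E$ be the associated cyclic cover. Let $Z^{(m)}_E$ be the series of the total space of $N$, with the tautological form vanishing to order $m-1$ along $E$. Thus $Z^{(2)}_E$ is the series of an even spin curve. Let $Z^-_E$ be the series of the odd spin curve $(E,\O)$.

\begin{lemma}\label{multiple}
$Z^{(m)}_E=Z^-_F/Z^-_E$, where on $F$ the insertions are pulled back from $E$ and $q$ is replaced by $q^m$.
\end{lemma}

\pf Consider surfaces $Y=(C\times F)/\Z_m$, where $\Z_m$ acts on a curve $C$, possibly disconnected, and acts on $F$ by deck transformations. Let $\Phi(Y)$ be the series of connected invariants in the nonzero classes that have degree zero over $C/\Z_m$. We weight these by their degree over $E$, and use insertions pulled back from $E$.

These classes have no contact with a regular fiber. So if $Y$ degenerates to $Y'\cup_FY''$, the degeneration formula \cite{Li} expresses $\Phi(Y)$ as the sum of the two relative series. Applying this also to the degenerations of $Y'$, $Y''$ and $\P^1\times F$ to the normal cone of a fiber gives
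\begin{equation}\label{sum}
\Phi(Y)=\Phi(Y')+\Phi(Y'')-\Phi(\P^1\times F).
\end{equation}
An abelian surface has $\Phi=0$. The product of $F$ with a genus two curve has a canonical divisor consisting of two fibers, and it degenerates to two abelian surfaces. Hence $\Phi(\P^1\times F)=-2\log Z_F^-$. Likewise $\Phi(\P^1\times E)=-2\log Z_E^-$.

Now let $C$ be a cyclic cover of an elliptic curve, totally branched at two points. The canonical divisor of $Y$ consists of two copies of $E$ of multiplicity $m-1$, and we can arrange that their normal bundles are $N$ and $N^{-1}$. Inversion on $E$ exchanges these bundles. It acts trivially on the invariants, since these have an even number of odd insertions. So $\Phi(Y)=2\log Z^{(m)}_E$.

Let the branch points collide, with the cover chosen to become trivial over the elliptic component. Then $Y$ degenerates to the union of an abelian surface and $(\P^1\times F)/\Z_m=\P(N\oplus\O)$. The latter deforms over $E$ to $\P^1\times E$. Thus (\ref{sum}) reads $2\log Z^{(m)}_E=-2\log Z^-_E+2\log Z_F^-$. \qed

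\section{The structure of the local invariants}

The theorem of \cite{GKLS}, written in terms of characters and with the degree zero components removed, is the case $h=0$ of (\ref{GWH}):
\begin{equation}\label{P1}
\Big\langle\prod_i\tau_{k_i}(\omega)\Big\rangle^{\bullet,\,\P^1}_d=\sum_{|\la|=d}a_\la(0)\prod_i\gamma_{k_i}p_{2k_i+1}(\la).
\end{equation}
Let ${\cal R}=\C[[t_0,t_1,\dots]]$ and $\bd_k=\bd/\bd t_k$. On a curve, write $\bt_k=t_k+\bs_k+b_k\omega$ with $\bs_k$ in $H^1$.

\begin{prop}\label{structure}
There are series $\bar a_\la,T_{\la,k}\in\cal R$, with constant terms $a_\la(0)$ and $\gamma_kp_{2k+1}(\la)$, such that for every spin curve
\[
Z_{D,N}=\sum_\la(-1)^{h^0(N)\ell(\la)}q^{|\la|}\,\bar a_\la^{\,1-h}\exp\Big(\sum_kb_kT_{\la,k}+\frac12\sum_{k,l}\bd_kT_{\la,l}\int_D\bs_k\bs_l\Big).
\]
\end{prop}

The proof has four steps. We repeatedly use the following observation. Partitions are distinguished by their odd power sums. So for finitely many $\la$, the exponentials $e^{bT_\la}=\exp\sum b_kT_{\la,k}$ are linearly independent over the series of bounded degree in the $b_k$. Indeed, a product of powers of operators $\bd/\bd b_k-T_{\mu,k}$ kills all terms but one, and is injective on the remaining term.

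\step1{Splitting into summands.}
Fix $d$. Let $V$ be the free $\cal R$-module on the odd partitions of $d$, with the nondegenerate form $(\ ,\ )$ that appears in (\ref{degeneq}). For a polynomial $P$ in the $\tau_k(\omega)$, let $\langle P\rangle\in\cal R$ be the series $Z_d(\P^1;t)$ with $P$ inserted. Let $v(P)\in V$ be the vector $(v_\mu(\P^1;t))$ with $P$ inserted. Proposition~\ref{degen} gives
\[
\langle PQ\rangle=(v(P),v(Q)).
\]
At $t=0$, the rank of the left-hand side is the number of strict partitions of $d$, by (\ref{P1}). By Euler's identity this is the rank of $V$. Nakayama's lemma now shows that $v$ is onto. Its kernel is then the radical of $\langle PQ\rangle$, which is an ideal. Thus $V$ is an $\cal R$-algebra, and at $t=0$ it is the algebra of functions on strict partitions of $d$.

By Hensel's lemma $V$ has a basis of orthogonal idempotents $\pi_\la$. Define $T_{\la,k}$ and $\bar a_\la$ by $v(\tau_k(\omega))=\sum T_{\la,k}\pi_\la$ and $\bar a_\la=(\pi_\la,\pi_\la)$. Their constant terms are as stated.

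Set $Z_\la(D;\bt)=(v(D;\bt),\pi_\la)$. The degeneration $D=D\#\P^1$ gives
\begin{equation}\label{split}
Z_d(D;\bt+b\,\omega)=\sum_{|\la|=d}Z_\la(D;\bt)\,e^{bT_\la}.
\end{equation}
By linear independence, $Z_\la$ is determined by the invariants of $D$, so it is deformation invariant. Also $Z_\la(D;\bt+b\,\omega)=Z_\la(D;\bt)e^{bT_\la}$. Comparing the exponentials in (\ref{degeneq}) gives
\begin{equation}\label{product}
Z_\la(D_1\#D_2)=Z_\la(D_1)\,Z_\la(D_2)/\bar a_\la.
\end{equation}
Every spin curve of positive genus deforms to a sum of elliptic ones. So it remains to prove the proposition for $h=1$.

\step2{The constant terms in genus one.}
Set $t=\bs=0$ and $Y_n=q^n\exp\sum b_k\gamma_kn^{2k+1}$. The monomials in the $Y_n$ are linearly independent. By (\ref{split}), the series of the even and odd elliptic spin curves are power series $P^+(Y)$ and $P^-(Y)$, with constant term $1$ and of degree at most one in each $Y_n$. Lemma~\ref{multiple} with $m=2$ gives
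\begin{equation}\label{square}
P^+(Y)\,P^-(Y)=P^-(Y^2),\qquad\text{where }Y^2=(Y_1^2,Y_2^2,\dots).
\end{equation}
Without insertions only \'etale covers contribute, and for $N=\O$ each connected one counts with sign $-1$ \cite{LP1}. Hence $P^-(q,q^2,\dots)=\prod(1-q^n)$.

Suppose inductively that $P^-=P_n\prod_{j<n}(1-Y_j)$, where $P_n$ involves only the $Y_j$ with $j\ge n$. Setting $Y_j=q^j$ shows that the monomial $Y_n$ has coefficient $-1$ in $P^-$. Write $P^\pm=A^\pm(1\pm Y_nQ^\pm)$ with $A^\pm,Q^\pm$ independent of $Y_n$. Then $Q^-(0)=1$. Comparing powers of $Y_n$ in (\ref{square}) gives $Q^+=Q^-$ and $Q^-(Y)^2=Q^-(Y^2)$. Looking at a nonconstant term of lowest degree, we see that $Q^-=1$. This completes the induction.

Thus $P^\pm=\prod(1\pm Y_n)$, which says that $Z_\la(E;0)=(-1)^{h^0(N)\ell(\la)}$.

\step3{Monodromy.}
We may now write $Z_\la(E;t+\bs)=(-1)^{h^0(N)\ell(\la)}\exp\Psi(t,\bs)$ with $\Psi(0,0)=0$. The monodromy group of a spin curve has finite index in $Sp(2h,\Z)$, so it is Zariski dense. Hence $Z_\la$ is invariant under $Sp(2h,\R)$. Apply this to $E\#E$ and the rotations that mix the two copies of $H^1(E)$. By (\ref{product}),
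\[
\Psi(t,\bs\cos\theta)+\Psi(t,\bs\sin\theta)=\Psi(t,\bs)+\Psi(t,0).
\]
So $\Psi$ has terms of degree $0$ and $2$ in $\bs$ only. Invariance under $SL(2,\R)$ then gives
\[
\Psi=\Psi_0(t)+\frac12\sum\Gamma_{kl}(t)\int_E\bs_k\bs_l,\qquad\Gamma_{kl}=\Gamma_{lk}.
\]

\step4{Translations.}
A circle in $E$ acts by translation on $E$ and on $\CM_{g,n}(E,d)$. Slant product with the action defines derivations $\iota$ of degree $-1$ on their cohomology, compatible with the evaluation maps. After passing to a double cover of the circle, the action lifts to $N$ and preserves its flat metric. So $\Ob$ is equivariant, as are the cotangent lines, and $\iota$ kills $e(\Ob)$ and the $\psi$ classes. For $n\ge1$ the moduli space and its virtual class split off a factor $E$ (cf.\ \cite{OP}). Hence every class in the image of $\iota$ integrates to zero.

Let $\vartheta$ be $\iota$ times an odd parameter. We have shown that $Z_d(E)$ is invariant under the variation $\delta t_k=\vartheta\bs_k$, $\delta\bs_k=b_k\vartheta\omega$. By linear independence the same holds for each $\Psi+\sum b_lT_{\la,l}$. Since $\bs_k\omega=0$, we have $\int\bs_k\vartheta\omega=-\vartheta\bs_k$. The terms linear in $\bs$ therefore give
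\[
\sum_k\vartheta\bs_k\Big(\bd_k\Psi_0+\sum_lb_l\big(\bd_kT_{\la,l}-\Gamma_{kl}\big)\Big)=0.
\]
Hence $\Psi_0=0$ and $\Gamma_{kl}=\bd_kT_{\la,l}$. This proves Proposition~\ref{structure}. \qed

\section{The invariants of an exceptional curve}

We now find $\bar a_\la$ and $T_{\la,k}$ from the Virasoro constraints of a toric surface. For a K\"ahler surface $X$, choose a basis $\phi_a\in H^{p_a,q_a}$ with $\phi_0=1$, and write $\bt_m=\sum t^a_m\phi_a$. Put $\tilde t^a_m=t^a_m-\delta_{m1}\delta_{a0}$. Let $\rho$ be multiplication by $c_1=c_1(X)$, and let $[x]^k_i$ be the elementary symmetric function of degree $k+1-i$ in $x,x+1,\dots,x+k$. With the usual sign conventions for odd classes \cite{Ge}, the Virasoro operators for $k\ge-1$ are
\begin{align}
L_k={}&\sum[m+p_a-\tfrac12]^k_i\,(\rho^i)_a^b\,\tilde t^a_m\bd_{m+k-i,b}
+\frac12\sum(-1)^{m+1}[\tfrac12-m-p_a]^k_i\,(\rho^i)^{ab}\bd_{m,a}\bd_{k-i-1-m,b}\notag\\
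&+\frac12\int_Xc_1^{k+1}\bt_0^2+\frac{\delta_{k0}}{48}\int_X(c_2-2c_1^2).\label{Lk}
\end{align}
The Virasoro conjecture states that $L_k(e^{\F^0}Z_X)=0$, where $\F^0$ is the degree zero potential. By homogeneity, nothing is lost by omitting the genus variable. The conjecture holds for $\P^2$ and for its one-point blowup ${\mathbb F}_1$ \cite{Gi}.

The degree zero invariants are Hodge integrals \cite{GP}:
\begin{equation}\label{F0}
\F^0=\int_X\big(G_0(\bt)+c_1G(\bt)+c_1^2G'(\bt)+c_2G''(\bt)\big)
\end{equation}
for universal series $G_0,G,G',G''$. Here $G_0$ is the genus zero potential of a point, which is divisible by $t_0^3$. Faber's evaluation of the $\la_g\la_{g-1}$ integral (see \cite{GP}) gives
\begin{equation}\label{faber}
\bd_lG(0)=-\int_{\CM_{l+1,1}}\psi^l\la_{l+1}\la_l=\tfrac12\gamma_l\,\zeta(-2l-1).
\end{equation}

\begin{prop}\label{solve}
$\bar a_\la=a_\la$ and $T_{\la,k}=\bd_kW_\la$.
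\end{prop}

\pf Let $X={\mathbb F}_1$, with exceptional class $e$, so $e^2=-1$ and $c_1\cdot e=1$. Since $e$ is extremal, the constraints hold for the part $e^{\F^0}Z_{\P^1,\O(-1)}$ of the partition function supported on multiples of $e$. By Proposition~\ref{structure} and linear independence,
\begin{equation}\label{each}
L_k\exp\Big(\F^0+\log\bar a_\la+\sum_lT_{\la,l}\int_e\bt_l\Big)=0\qquad\text{for each }\la.
\end{equation}

\step1{The equations on $t_0=0$.}
Let $(x)_k=x(x+1)\cdots(x+k-1)$. For $k\ge0$ put
\[
V_k=\sum_{m\ge1}(m-\tfrac12)_{k+1}\,\tilde t_m\bd_{m+k}.
\]
For a sequence $T_l$, write $\hat T_l=(\frac12)_{l+1}T_l$. Let $G_l=\bd_lG$. On $t_0=0$ the first and second derivatives of $G_0$ vanish. Divide (\ref{each}) by the exponential and subtract the same equation for $\la=\emptyset$. The terms linear in the $H^2$ variables and the terms free of them give, with $\la$ suppressed,
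\begin{align}
V_kT_l&=-(l+\tfrac12)_{k+1}\,T_{l+k},\label{eqT}\\
V_k\log\bar a&=\sum_{i+j=k-1}\Big(\tfrac12\hat T_i\hat T_j-\hat G_i\hat T_j\Big)-\sum_{m\ge1}[m-\tfrac12]^k_1\,\tilde t_mT_{m+k-1}.\label{eqa}
\end{align}
In the equation for $\la=\emptyset$, the terms linear in the $H^2$ variables show that the $G_l$ also satisfy (\ref{eqT}). Since $V_k$ is a nonzero multiple of $\bd_{k+1}$ plus terms that preserve degree, these equations determine their solutions from the constant terms.

\step2{Solving the equations.}
Put $\xi=-x^2/8$ and $A_l(x)=\gamma_lx^{2l+1}$. Then
\[
\hat A_l=\tfrac12x\xi^l,\qquad(l+\tfrac32)_k\,A_{l+k}=\xi^kA_l.
\]
On $t_0=0$ we have $u=0$ and $I_j=t_j$, so (\ref{defx}) reads $y=-\sum_{m\ge1}\tilde t_mA_{m-1}(x)$. At fixed $x$ this gives $V_ky=\frac12\xi^kx\,dy/dx$. Hence at fixed $y$,
\begin{equation}\label{flow}
V_kx_n=-\tfrac12x_n\xi_n^k,\qquad\text{where }\xi_n=-x_n^2/8.
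\end{equation}
It follows that $A_l(x_n)$ satisfies (\ref{eqT}). Comparing constant terms, and using (\ref{faber}), we get
\begin{equation}\label{TG}
T_{\la,l}=\sum_{n\in\la}A_l(x_n),\qquad G_l=\frac12\zsum_mA_l(x_m).
\end{equation}

Next, (\ref{flow}) gives
\[
V_k\varphi(m,n)=x_mx_n\frac{\xi_m^k-\xi_n^k}{x_m^2-x_n^2}=-\frac12\sum_{i+j=k-1}\hat A_i(x_m)\hat A_j(x_n).
\]
By (\ref{defkappa}) and (\ref{defa}),
\[
\log\frac{a_\la}{a_\la(0)}=-\sum_{m,n\in\la}\varphi(m,n)+\sum_{n\in\la}\zsum_m\varphi(m,n)+\sum_{n\in\la}\Big(2n\log\frac n{x_n}-\sum_{m\ge1}\eta_{m-1}\tilde t_mA_{m-1}(x_n)\Big).
\]
Under $V_k$, the first two sums give the first sum in (\ref{eqa}). For the last sum, note that
\begin{align*}
V_k\Big(2n\log\frac n{x_n}\Big)&=n\xi_n^k=-\sum_m(m+\tfrac12)_k\,\tilde t_mA_{m+k-1}(x_n),\\
V_k\sum_m\eta_{m-1}\tilde t_mA_{m-1}(x_n)&=\sum_m(m-\tfrac12)_{k+1}(\eta_{m+k-1}-\eta_{m-1})\,\tilde t_mA_{m+k-1}(x_n),
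\end{align*}
and that $[m-\frac12]^k_1=(m+\frac12)_k+(m-\frac12)_{k+1}(\eta_{m+k-1}-\eta_{m-1})$. So $a_\la$ satisfies (\ref{eqa}), and $\bar a_\la=a_\la$ on $t_0=0$.

\step3{The string equation.}
Let ${\cal S}=\bd_0-\sum t_{k+1}\bd_k$. Then ${\cal S}u=1$ and ${\cal S}I_j=0$ for $j\ge1$. Hence ${\cal S}x_n=0$, ${\cal S}a_\la=0$ and ${\cal S}w_n=n$. On $t_0=0$, for $k\ge1$, we have $\bd_kx\cdot dy/dx=A_{k-1}(x)$, so
\[
\bd_kw_n=-\frac14\int_0^{x_n}xA_{k-1}(x)\,dx=A_k(x_n).
\]
The equation ${\cal S}w_n=n$ and (\ref{defx}) then give $\bd_0w_n=x_n=A_0(x_n)$. By (\ref{TG}), $T_{\la,k}=\bd_kW_\la$ on $t_0=0$.

The case $k=-1$ of (\ref{each}) says that ${\cal S}\bar a_\la=0$ and ${\cal S}T_{\la,k}=T_{\la,k-1}$, with $T_{\la,-1}=0$. The series $a_\la$ and $\bd_kW_\la$ satisfy the same equations, because $[{\cal S},\bd_k]=\bd_{k-1}$. Solutions are determined by their restrictions to $t_0=0$, so the proposition follows. \qed

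\section{Smoothing the canonical divisor}

An effective divisor $D=\sum m_iD_i$ is {\em numerically connected} if $A\cdot B>0$ whenever $D=A+B$ with $A,B$ effective and nonzero. Define its {\em excess} to be $\nu(D)=\sum(m_i-1)$. In this section $K$ is the canonical bundle of the germ.

\begin{theorem}[Smoothing]\label{smoothing}
Let $(U,\a)$ be a canonical germ whose divisor $D$ is numerically connected. There is a family $(J_\ep,\a_\ep)$ as in Lemma~\ref{conserve} such that, for all small $\ep\neq0$:
\begin{itemize}
\item[(i)] $D_\ep$ is numerically connected and $h^0(D_\ep,K)\equiv h^0(D,K)$ mod $2$;
\item[(ii)] $\nu(D_\ep)<\nu(D)$ if $D$ is not reduced, and $D_\ep$ is smooth if $D$ is reduced.
\end{itemize}
\end{theorem}

The plan is to perturb $\a$ away from one point of each component, and then fill in the missing points with new charts. Set $D'=D-D_{\rm red}$. If $D'\ne0$, then Riemann-Roch and numerical connectedness give
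\begin{equation}\label{index}
h^0(D',K)-h^1(D',K)=K\cdot D'-\tfrac12D'\cdot(D'+K)=\tfrac12\,D'\cdot D_{\rm red}>0.
\end{equation}
We will reduce the filling problem to at most $h^1(D',K)$ equations in $h^0(D',K)$ unknowns.

\step1{A normal form on annuli.}
Choose a smooth point $o_i$ of $D_{\rm red}$ on each $D_i$. Choose disjoint charts ${\cal V}_i=\{|z|<3,\ |y|<\delta_0\}$ centered at these points, in which
\[
\a=d(y^{m+1})\wedge dz,\qquad m=m_i.
\]
After shrinking $U$, we can assume that the sets ${\cal V}_i\cap\{|z|\le2\}$ are closed in $U$. The curve $D_{\rm red}\setminus\{o_i\}$ has no compact component, so it is Stein. By Siu's theorem \cite{S} it has a Stein neighborhood $\Omega$ in $U\setminus\{o_i\}$. Fix $\delta$ so that $\Omega$ contains the sets ${\cal A}_i=\{\frac12\le|z|\le2,\ |y|\le\delta\}$, and put
\[
\Omega_0=\Omega\setminus\bigcup\{|z|\le\tfrac12\},\qquad\Omega_1=\Omega\cap\bigcup{\cal V}_i.
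\]
Also fix a neighborhood $O\Subset\Omega_0$ of $D\setminus\bigcup\{|z|<1\}$.

Let $\cal W$ be the Banach algebra of series $\sum c_{jk}z^jy^k$, with $j\in\Z$ and $k\ge0$, such that $\sum|c_{jk}|2^{|j|}\delta^k<\infty$. Let $\cal B$ be the Banach space of holomorphic 2-forms $\beta$ on $O\cup\bigcup{\rm int}\,{\cal A}_i$ that are bounded on $O$ and have the form $g\,dy\wedge dz$, with $g\in\cal W$, on each ${\cal A}_i$.

For small $\beta$ we can solve, on each ${\cal A}_i$, the equation
\begin{equation}\label{versal}
y^{m+1}+\int_0^yg\,dy\ =\ \phi^{m+1}+\sum_{k=0}^{m-1}f_k(z)\,\phi^k
\end{equation}
for $\phi\in\cal W$ near $y$ and small $f_k(z)\in\cal W$. Indeed, the right-hand side is polynomial in $(\phi,f)$, and its derivative at $(y,0)$ is the isomorphism $(\dot\phi,\dot f)\mapsto(m+1)y^m\dot\phi+\sum\dot f_ky^k$. The solution depends holomorphically on $\beta$. In the coordinates $(z,\phi)$,
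\begin{equation}\label{normal}
\a+\beta=\Big((m+1)\phi^m+\sum_{k=1}^{m-1}kf_k(z)\phi^{k-1}\Big)\,d\phi\wedge dz.
\end{equation}

Let ${\cal P}\cong\ell^1$ be the direct sum, over $i$, of the spaces of elements of $\cal W$ that involve only the monomials with $j<0$ and $k\le m_i-2$. Define a holomorphic map $\Theta$ from a ball in $\cal B$ to $\cal P$ by taking the negative powers of $z$ in $\sum kf_k(z)y^{k-1}$. Its derivative $T$ at $0$ takes the negative powers of $z$ in $g$ modulo $y^{m-1}$.

Suppose that $\beta(\ep)$ is a holomorphic arc in $\Theta^{-1}(0)$ with $\beta(0)=0$. Then the coefficients in (\ref{normal}) extend over the disk $|z|<2$. Glue a polydisk, carrying the form (\ref{normal}), to the exterior of the sets $\{|z|\le1\}$ by the map $(z,y)\mapsto(z,\phi)$. This produces a holomorphic family of surfaces with 2-forms. Cutting off $\phi-y$ in the region $\frac23<|z|<1$ identifies it smoothly with a family $(J_\ep,\a_\ep)$ on a fixed neighborhood of $D$. Outside the sets $\{|z|\le1\}$ we have $J_\ep=J$ and $\a_\ep=\a+\beta(\ep)$.

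If $D$ is reduced, then ${\cal P}=0$. Take $\beta(\ep)=\ep\beta$, where $\beta\in H^0(\Omega,K)$ is nonzero at the singular points of $D$. At these points $\a/\beta$ has isolated critical points, so $D_\ep$ is smooth. In Step~2 we assume that $D$ is not reduced.

\step2{The dimension count.}
Each $p\in\cal P$ is a \v Cech cocycle for $K|_{D'}$, with respect to the cover by $D'\cap\Omega_0$ and $D'\cap\bigcup{\cal V}_i$. We claim that $p\in{\rm im}\,T$ if this cocycle is a coboundary $\theta_0-\theta_1$.

Since $\Omega$ is Stein, $p\,dy\wedge dz=\beta_0-\beta_1$ with $\beta_j\in H^0(\Omega_j,K)$. The differences $\beta_j|_{D'}-\theta_j$ glue to a section on $D'\cap\Omega$, and this section extends to $\Omega$. After subtracting the extension we have $\beta_j|_{D'}=\theta_j$. The form $\beta_1$ is holomorphic near each ${\cal A}_i$, so $\beta_0\in\cal B$. Modulo $y^{m-1}$, the form $\beta_1$ has no negative powers of $z$. Hence $T\beta_0=p$, proving the claim.

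Thus ${\rm im}\,T$ has codimension at most $h^1(D',K)$, and in particular it is closed. Let $\Pi$ be a projection of $\cal P$ along ${\rm im}\,T$ onto a complement. Lifting the basis of $\ell^1$ by the open mapping theorem gives a bounded map $Q:{\cal P}\to\cal B$ with $TQ=1-\Pi$.

Sections of $K|_{D'}$ also extend from $D'\cap\Omega$ to $\Omega$. So there is a subspace $H\subset H^0(\Omega,K)$ that restricts isomorphically onto $H^0(D',K)$, and $T$ vanishes on $H$. By the Implicit Function Theorem, the equation $(1-\Pi)\Theta(v+Qp)=0$ has a holomorphic solution $p=p(v)\in{\rm im}\,T$ for small $v\in H$, with $p(v)=O(|v|^2)$. The remaining condition
\[
\Pi\,\Theta(v+Qp(v))=0
\]
consists of fewer than $\dim H$ equations, by (\ref{index}). Its zero set therefore contains a nonconstant arc through $0$. We obtain an arc in $\Theta^{-1}(0)$ of the form
\begin{equation}\label{arc}
\beta(\ep)=\ep^kv+O(\ep^{k+1}),\qquad k\ge1,\quad v|_{D'}\ne0.
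\end{equation}

\step3{The new divisor.}
Let $\Delta_i$ be the disk $z=z_0$ in ${\cal V}_i$, for a generic $z_0$ with $1<|z_0|<2$. We may assume that $U$ retracts onto $D$ and that these disks are closed in $U$. They are holomorphic for every $\ep$, and a compact cycle $A$ has homology class $\sum(A\cdot\Delta_i)D_i$. If $A$ is a nonzero effective divisor for $J_\ep$, these coefficients are nonnegative. They are not all zero, because $J_\ep$ is tame. A decomposition of $D_\ep$ thus gives a decomposition of $D$ with the same classes. Hence $D_\ep$ is numerically connected.

For the parity we use Mumford's argument \cite{Mu}. The $D_\ep$ form a flat family of Gorenstein curves, and $N=K|_{D_\ep}$ is a square root of the dualizing sheaf. Let $\Sigma$ be the divisor cut out on $D_\ep$ by a large multiple of $\sum\Delta_i$. The residue pairing makes $H^0(N(\Sigma)/N(-\Sigma))$ a family of nondegenerate quadratic spaces. In it, $H^0(N(\Sigma))$ and $H^0(N/N(-\Sigma))$ are families of maximal isotropic subspaces. They intersect in $H^0(N)$, so $h^0(N)$ is constant mod $2$. This proves (i).

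Finally, suppose that $D$ is not reduced. By (\ref{arc}) there is an $i$ such that the coefficient of $v$ on $\Delta_i$ is not divisible by $y^{m-1}$, where $m=m_i$. The Weierstrass polynomial of $\a_\ep$ on $\Delta_i$ is $y^m+O(\ep^k)$, and one of its coefficients in degree at most $m-2$ has order exactly $\ep^k$. It cannot equal $(y-c)^m$ for small $\ep\ne0$, since then $c=O(\ep^k)$ and those coefficients would be $O(\ep^{2k})$. So $D_\ep$ meets $\Delta_i$ in at least two points, and it meets each of the other disks. Every component of $D_\ep$ meets some disk, and therefore
\[
\nu(D_\ep)\ \le\ \big(D_\ep-(D_\ep)_{\rm red}\big)\cdot\sum_j\Delta_j\ \le\ \sum_j(m_j-1)-1.
\]
This proves (ii) and completes the proof of Theorem~\ref{smoothing}. \qed

\section{The proof of the Main Theorem}

\noindent{\bf Step 1 --- Spin curves.} Taylor expansion gives
\[
\int_DW_\la(\bt)=\sum_kb_k\,\bd_kW_\la+\frac12\sum_{k,l}\bd_k\bd_lW_\la\int_D\bs_k\bs_l.
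\]
So part (a) follows from Propositions~\ref{structure} and \ref{solve}.

\step2{Numerically connected divisors.}
We claim that every canonical germ with numerically connected divisor $D$ has
\begin{equation}\label{germ}
Z_{U,\a}=\sum_\la(-1)^{h^0(D,K)\ell(\la)}\,q^{|\la|D}\,a_\la^{-D^2}\exp\int_DW_\la(\bt).
\end{equation}
If $D$ is smooth this is part (a), since $N=K|_D$ and $h-1=D^2$. The right-hand side depends only on the homology class of $D$ and on the parity. Theorem~\ref{smoothing} and Lemma~\ref{conserve}, applied to one coefficient at a time, now give (\ref{germ}) first for reduced $D$, and then for all $D$ by induction on the excess.

\step3{Surfaces.}
After a deformation, $X$ is the blowup of its minimal model at distinct points that lie outside a canonical divisor. Each exceptional curve contributes the factor (\ref{mainA}) with $h=0$. The classes arising from different components of the canonical divisor are orthogonal, so (\ref{mainB}) factors in the same way. We may therefore assume that $X$ is minimal. For K3 surfaces and tori the canonical divisor is empty, and both sides equal $1$.

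If $X$ is of general type, every canonical divisor $D$ is numerically connected \cite[VII.6]{BHPV}. The sequence $0\to\O\to K\to K|_D\to0$ gives
\[
h^0(D,K)=p_g-1+\dim\ker\big(\a:H^1(\O)\to H^1(K)\big).
\]
By Serre duality this map is a skew form on $H^1(\O)$. Hence $h^0(D,K)\equiv p_g-1+h^1(\O)\equiv\chi$ mod $2$, and (\ref{germ}) is (\ref{mainB}).

If $X$ is properly elliptic, we can deform it so that the reduced multiple fibers $F_j$ are smooth (\cite[Ch.~I]{FM}; cf.\ \cite{LP1}). By Kodaira's formula, a canonical divisor is the sum of $\sum(m_j-1)F_j$ and $\chi+2b-2$ whole fibers. Near a fiber write $\a=z^k\a_0$, where $z$ is a coordinate on the base and $\a_0$ generates the local 2-forms over the base. Apply Lemma~\ref{conserve} to the forms $(z^k-\ep)\a_0$. This replaces the whole fibers by distinct regular ones.

Put $Y_n(B)=q^{nB}\exp\int_Bw_n(\bt)$. By part (a), each regular fiber contributes $\prod_n(1-Y_n(F))$. The normal bundle of $F_j$ has order $m_j$. So by Section~1 and Lemma~\ref{multiple}, the divisor $(m_j-1)F_j$ contributes
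\[
\prod_n\frac{1-Y_n(F_j)^{m_j}}{1-Y_n(F_j)}.
\]
All intersection numbers among the fiber classes vanish, so the product of these contributions is (\ref{mainB}). \qed

\section{Virasoro constraints}

\begin{theorem}\label{Vir}
For every compact K\"ahler surface with $p_g>0$ and every $k\ge-1$, we have $L_k(e^{\F^0}Z_X)=0$.
\end{theorem}

\pf We show that $L_k$ kills each summand given by (\ref{mainB}). Up to a constant, such a summand is $e^\F$ with $\F=\int_X\Lambda(\bt)$, where by (\ref{F0})
\[
\Lambda=G_0+c_1G+c_1^2G'+c_2G''+\sum_nB_nw_n-\sum_nB_n^2\log\kappa_n+2\sum_{m<n}B_mB_n\log\frac{x_n+x_m}{x_n-x_m}.
\]
Every class $B$ with $\sigma(B)\ne0$ has type $(1,1)$ and satisfies $c_1\cdot B=-B^2$.

Let a superscript $(p)$ denote the component in $H^{p,*}(X)$. We compute $e^{-\F}L_ke^\F$ from (\ref{Lk}). Apart from the last two terms of (\ref{Lk}), it is a combination, with universal coefficients, of terms of three kinds.
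\begin{itemize}
\item The first order part of $L_k$ gives the integrals $\int_Xc_1^i\,\tilde\bt_m^{(p)}\,\bd_l\Lambda$.
\item Products of first derivatives give the integrals $\int_Xc_1^i\,(\bd_m\Lambda)^{(p)}\,\bd_l\Lambda$.
\item Second derivatives give the supertraces on $H^{p,*}$ of multiplication by $c_1^i\,\bd_m\bd_l\Lambda$. These vanish for $i>0$. For $i=0$ they equal $(-1)^p\chi(\Omega^p_X)\,\bd_m\bd_lG_0(t)$, and $\chi(\Omega_X^p)$ is a universal combination of $c_1^2$ and $c_2$.
\end{itemize}
Expand around $\bt^{(0)}$. Only the part of holomorphic degree two survives integration. After replacing $c_1B_n$ by $-B_n^2$, we obtain
\begin{equation}\label{defect}
e^{-\F}L_ke^\F=\sum_\theta\int_X\theta\cdot\Phi_\theta(\bt^{(0)}),
\end{equation}
where $\theta$ runs over the monomials
\[
\bt_l^{(2)},\quad\bt^{(1)}_l\bt^{(1)}_m,\quad c_1\bt^{(1)}_l,\quad c_1^2,\quad c_2,\qquad B_n\bt_l^{(1)},\quad B_n^2,\quad B_mB_n.
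\]
The series $\Phi_\theta\in\cal R$ depend neither on $X$ nor on the classes $B_n$.

The same computation applies to $\P^2$ and ${\mathbb F}_1$, where $\bt^{(0)}=t$. With all $B_n=0$, (\ref{defect}) vanishes for both surfaces. Their Chern numbers $(c_1^2,c_2)$ are $(9,3)$ and $(8,4)$, which are linearly independent. Hence $\Phi_\theta=0$ for the first five types of monomial.

By (\ref{each}) and Proposition~\ref{solve}, (\ref{defect}) also vanishes on ${\mathbb F}_1$ whenever every $B_n$ is $0$ or $e$. Taking one $B_n$ nonzero shows that $\Phi_\theta=0$ for the next two types, and taking two nonzero shows it for the last. So (\ref{defect}) vanishes for every $X$. \qed

\bigskip
\noindent{\bf Remarks on calculations}
\medskip

\noindent(1) Let $X$ be minimal of general type, and let $H_i\in H^2(X)$. Since $a_{(3)}(0)=1/9$ and $a_{(2,1)}(0)=1/18$, the first degree beyond the formulas of \cite{MP} is
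\[
\Big\langle\prod_i\tau_{k_i}(H_i)\Big\rangle^\bullet_{3K}=\Big((-1)^\chi\,9^{K^2}\prod_i3^{2k_i+1}+18^{K^2}\prod_i(2^{2k_i+1}+1)\Big)\prod_i\gamma_{k_i}\,(K\cdot H_i).
\]

\noindent(2) From (\ref{defkappa}) one finds $\bd_2\log\kappa_n(0)=(16n^3-12n^2-n)/72$. For an exceptional curve this gives the connected invariants $\langle\tau_2(1)\rangle_{1,e}=1/24$ and $\langle\tau_2(1)\rangle_{0,2e}=1/2$. These agree with the genus one topological recursion relation and with the $J$-function of ${\mathbb F}_1$.

\medskip
\noindent(3) The Main Theorem determines all descendant integrals. It does not determine the pairing of the class (\ref{LP}) with non-tautological classes on $\CM_{g,n}$. We also leave open whether (\ref{mainB}) holds for every symplectic 4-manifold with $b^+>1$, with $\sigma$ given by the Seiberg-Witten invariants.

\end{document}
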